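\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Af}{\mathfrak{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}_2}

\title{Complexity of cubes and Sturmian configurations in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
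\subjclass[2020]{37B10 (primary), 68R15, 52C23}
\keywords{Morse--Hedlund Theorem, Nivat's Conjecture, Sturmian systems, block complexity}

\begin{document}

\begin{abstract}
Classical theorems of Morse, Hedlund and Coven determine the least complexity of a nonperiodic sequence and identify the sequences that come within a constant of it. We prove a version of these theorems for $\Z^d$, for every $d$. Suppose that a configuration has at most $n^d+Cn^{d-1}$ patterns on the cube of side $n$, for infinitely many $n$. Then either its orbit closure contains arbitrarily thick periodic tubes, or the coordinates split into blocks and the configuration codes a product of circle rotations, one for each block. The first alternative includes the known counterexamples to the analog of Nivat's Conjecture for $d\geq3$. When it is excluded, the complexity is at least $n^d+n^{d-1}$ for all large $n$, and this is sharp. The proof treats the local functions on the orbit closure as a module over a ring of Laurent polynomials and reduces this module one coordinate at a time.
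\end{abstract}

\maketitle

\section{Configurations of least complexity}

\subsection{Background and statement of the theorem}

The theory of low complexity sequences rests on two results. The first, due to Morse and Hedlund~\cite{MH1}, is that a nonperiodic bi-infinite sequence has at least $n+1$ words of each length $n$. The second describes the extremal case. The uniformly recurrent sequences attaining the bound are the Sturmian sequences, which code irrational rotations~\cite{MH2,CH}. Those exceeding it by a bounded amount are images of Sturmian sequences under morphisms~\cite{Co,Pa,Ca1}.

Nivat's Conjecture~\cite{Ni} asks for the first result in $\Z^2$: a configuration with at most $mn$ patterns on some $m\times n$ rectangle should be periodic. It was proved for height two by Sander and Tijdeman~\cite{ST2}, for height three by Cyr and Kra~\cite{CK1}, and for height four by Colle and Garibaldi~\cite{CG}. It also holds with $mn/2$ in place of $mn$~\cite{CK2}, when the bound is assumed for infinitely many rectangles~\cite{KS}, and for uniformly recurrent configurations~\cite{KM}.

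Published analogs of the second result assume an exact formula for the complexity. In $\Z^2$, Cassaigne~\cite{Ca2} listed the configurations of complexity $mn+1$, and Berth\'e and Vuillon~\cite{BV} showed that the uniformly recurrent ones of complexity $mn+n$ code rotations. In $\Z^d$, Barbieri and Labb\'e~\cite{BaL} characterized codings of rotations by their complexity on all connected shapes, assuming the existence of an asymptotic pair of a prescribed form.

For $d\geq3$ even the first result fails~\cite{ST1}. Two skew lines drawn on a blank background form a nonperiodic configuration in $\Z^3$ with only $O(n^2)$ patterns on the cube of side $n$. This example does retain some periodicity, of the following kind. We show that nothing else obstructs either result.

Let $\A$ be a finite alphabet, and let $\Z^d$ act on $\A^{\Z^d}$ by $(T^ux)(p)=x(p+u)$. A \emph{subshift} is a nonempty closed invariant set $X\subseteq\A^{\Z^d}$, such as the orbit closure of a configuration. Write $Q_n$ for the cube $[0,n)^d$, and $P_X(n)$ for the number of restrictions to $Q_n$ of points of $X$.

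\begin{definition}
A subshift $X$ \emph{has periodic tubes} if for every $r\in\N$ there are $x\in X$ and $v\in\Z^d\setminus\{0\}$ such that $x$ has the same pattern on all the cubes $Q_r+jv$, $j\in\Z$.
\end{definition}

\begin{definition}
Let $I$ be a nonempty set of coordinates. Let $G=\T\times L$, where $\T=\R/\Z$ and $L$ is a finite abelian group, and let $\varphi\colon\Z^I\to G$ be an injective homomorphism with dense image. Form the Cantor set $\widehat G$ by splitting each point $\varphi(u)$ into a left and a right copy $\varphi(u)^\pm$. Translation by $\varphi$ makes $\widehat G$ a minimal $\Z^I$-system, which we call \emph{Sturmian}.

Given a partition $\{1,\dots,d\}=I_1\sqcup\dots\sqcup I_s$ and Sturmian $\Z^{I_j}$-systems $\widehat G_j$, we call $\widehat G_1\times\dots\times\widehat G_s$ a \emph{Sturmian product}. Here $\Z^d=\prod_j\Z^{I_j}$ acts factor by factor.
\end{definition}

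A point in a subshift conjugate to a Sturmian product has the form
$$
x(u_1,\dots,u_s)=c\bigl(\theta_1+\varphi_1(u_1),\dots,\theta_s+\varphi_s(u_s)\bigr),\qquad u_j\in\Z^{I_j},
$$
where $c$ is a step function. The case $s=1$ includes the codings of discrete hyperplanes. The case $s=d$ includes the superpositions of $d$ Sturmian sequences, one along each axis.

\begin{theorem}\label{th:main}
Let $d\geq1$ and let $X\subseteq\A^{\Z^d}$ be a subshift. Assume that there is a constant $C$ such that $P_X(n)\leq n^d+Cn^{d-1}$ for infinitely many $n$. Then exactly one of the following holds:
\begin{enumerate}
\item $X$ has periodic tubes;
\item $X$ is topologically conjugate to a Sturmian product.
\end{enumerate}
Conversely, every subshift conjugate to a Sturmian product satisfies such a bound for all $n$.
\end{theorem}

No recurrence is assumed, and the hypothesis is an inequality along an arbitrarily sparse sequence of cubes. For $d=1$ the theorem is classical. The case of main interest is $d\geq3$.

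\subsection{Consequences}
The following two statements are deduced in Section~\ref{sec:end}.

\begin{corollary}\label{cor:gap}
Suppose that $X$ does not have periodic tubes. Then
$$
P_X(n)\geq n^d+n^{d-1}\quad\text{for all large }n,
$$
and equality can hold for all large $n$. The limit $a=\lim_n(P_X(n)-n^d)/n^{d-1}$ exists and is a positive integer or $\infty$. If $a<\infty$, then $P_X$ is eventually a polynomial and $X$ is conjugate to a Sturmian product with at most $a$ factors.
\end{corollary}

\begin{corollary}\label{cor:minimal}
Suppose that $X$ is infinite and that $T^v$ acts minimally on $X$ for every $v\neq0$. Then $\liminf_n(P_X(n)-n^d)/n^{d-1}<\infty$ if and only if $X$ is conjugate to a Sturmian system with $G=\T$.
\end{corollary}

Uniform recurrence and nonperiodicity cannot replace the assumption on tubes.

\begin{example}
Let $d\geq2$, and choose integers $2\leq L_1\mid L_2\mid\cdots$ with $L_{k+1}>L_k^d$ and $L_0=1$. Put $\eta(0)=0$. For $u\neq0$, let $\eta(u)$ be the parity of the largest $k$ with $u\in L_k\Z^d$. Then $\eta$ is uniformly recurrent and not periodic. A cube of side $n=L_{k+1}$ contains one point of $L_{k+1}\Z^d$, and away from that point $\eta$ agrees with a fixed $L_k\Z^d$-periodic configuration. Hence $\eta$ has at most $n^d+L_k^d<n^d+n$ patterns on $Q_n$.
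\end{example}

\subsection{Translation to algebra}
For $S\subseteq\Z^d$, let $V(S)$ be the algebra of functions $X\to\F$ that depend on finitely many coordinates, all lying in $S$. Then $\dim V(Q_n)=P_X(n)$. For a subgroup $\Gamma\leq\Z^d$, let $R_\Gamma$ be the ring of Laurent polynomials over $\F$ with exponents in $\Gamma$. Setting $t^uf=f\circ T^u$ makes $M=V(\Z^d)$ a module over $R=R_{\Z^d}$, with $t^uV(S)=V(S+u)$.

The use of Laurent polynomials in this subject is due to Kari and Szabados~\cite{KS}, who studied the annihilator of a configuration. We work instead with all local functions at once, and with the rank of the module they form. Pairs of points that agree on a half-space come from Boyle and Lind~\cite{BoL}, and Cyr and Kra~\cite{CK2,CK1} introduced their use in counting patterns. Summing a local function along an asymptotic pair, as in Section~\ref{sec:pairs}, is the idea behind the indistinguishable pairs of~\cite{BaL}.

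In Section~\ref{sec:modules} we show that without periodic tubes every nonzero module in sight has positive rank. The complexity bound then forces rank one, and with it simplicity. Section~\ref{sec:pairs} shows that an asymptotic pair makes $X$ Sturmian. Section~\ref{sec:layers} passes to successive boundary layers and stops at the lowest dimension $k$ in which a layer is not discrete. If $k=d$ we obtain an asymptotic pair. If $k<d$, we show in Section~\ref{sec:end} that $X$ splits as a product, and we conclude by induction on $d$.

\subsection{Conventions}\label{sec:conv}
We name two hypotheses on a subshift $X$:
\begin{align}
&\text{No $x\in X$ is constant on a set $u+\Z v$ with $v\neq0$.}\tag{H1}\label{H1}\\
&\text{$P_X(N)\leq N^d+CN^{d-1}$ for all $N$ in an infinite set $\Nc$, where $C\geq0$.}\tag{H2}\label{H2}
\end{align}
If $X$ does not have periodic tubes, then recoding it by its patterns on a large cube $Q_r$ gives a conjugate subshift satisfying~\eqref{H1}. This replaces $P_X(n)$ by $P_X(n+r-1)$, so it preserves~\eqref{H2} up to a change of $C$ and $\Nc$.

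Under~\eqref{H1} no point of $X$ has a nonzero period. By compactness,
\begin{equation}\label{eq:sep}
\text{if $u\neq u'$, then $T^ux$ and $T^{u'}x$ differ on any set containing arbitrarily large cubes.}
\end{equation}
A subset of $\Z^k$ is \emph{syndetic} if it meets every cube of some fixed size. For a homomorphism $\ell\colon\Gamma\to\R$ and a nonzero $q\in R_\Gamma$, we write $\deg_\ell q$ for the maximum of $\ell$ on the exponents of $q$. This degree is additive under products. The \emph{width} $w(J)$ of a nonempty finite set $J\subset\Z^k$ is the sum of the diameters of its $k$ coordinate projections.

\section{Sturmian products and modules of rank one}\label{sec:modules}

\subsection{The complexity of a Sturmian product}
Let $X$ be a subshift identified with a Sturmian product $\prod_j\widehat G_j$, and let $c(x)=x(0)$. The \emph{jump set} $J_j\subset\Z^{I_j}$ consists of those $u$ for which $c$ distinguishes two points that have $j$th coordinates $\varphi_j(u)^\pm$ and agree in all other coordinates. Since $c$ is locally constant, $J_j$ is finite. Cutting each $\widehat G_j$ along $\varphi_j(J_j)$ gives finitely many arcs and circles, and $c$ is constant on each product of these.

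\begin{proposition}\label{prop:sturm}
In this situation:
\begin{enumerate}
\item Each $J_j$ has at least two elements, and for all large $n$,
$$
P_X(n)=\prod_j\bigl|J_j-[0,n)^{I_j}\bigr|.
$$
For large $n$ this is a polynomial $n^d+\bigl(\sum_jw(J_j)\bigr)n^{d-1}+\cdots$, and it is at least $n^d+n^{d-1}$.
\item $X$ does not have periodic tubes.
\item The identity is the only automorphism of $X$ of finite order.
\end{enumerate}
\end{proposition}

For $s=1$, formulas of this type appear in~\cite{BV,BaL}.

\begin{proof}
Let $\pi\colon X\to G=\prod_jG_j$ be the natural map. It is continuous and $\Z^d$ acts on $G$ by isometries. So for every $\varepsilon>0$, two points with the same pattern on a sufficiently large cube have $\varepsilon$-close images.

(1) The set $J_j$ is nonempty because the translates of $c$ separate points, and a step function on a circle cannot have exactly one jump. For large $n$, the set $\varphi_j(J_j-[0,n)^{I_j})$ meets every circle of $G_j$, so it cuts $\widehat G_j$ into $|J_j-[0,n)^{I_j}|$ arcs. The pattern on $Q_n$ is constant on each product of arcs.

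Conversely, suppose $\theta$ and $\theta'$ have the same pattern on $Q_n$ but lie in different arcs of $\widehat G_j$. Their images are $\varepsilon$-close, so the short interval between $\theta_j$ and $\theta_j'$ contains a cut $\varphi_j(u-p_j)$ with $u\in J_j$ and $p_j\in[0,n)^{I_j}$. There are arcs $A_i$ for $i\neq j$, depending only on $u$, such that $c$ is independent of the other coordinates while they lie in the $A_i$, and jumps across $\varphi_j(u)$ there. For small $\varepsilon$ and large $n$ we can choose $p_i\in[0,n)^{I_i}$ so that translation by $\varphi_i(p_i)$ moves both $\theta_i$ and $\theta'_i$ into $A_i$. No other point of $\varphi_j(J_j)$ is within $\varepsilon$ of $\varphi_j(u)$. So the two patterns differ at $p=(p_1,\dots,p_s)$, a contradiction.

For finite $J\subset\Z^b$, inclusion and exclusion shows that $|J-[0,n)^b|$ is eventually a polynomial. The set $J-[0,n)^b$ fills its bounding box up to $O(n^{b-2})$ points, so this polynomial begins $n^b+w(J)n^{b-1}$. Two distinct translates of $[0,n)^b$ cover at least $n^b+n^{b-1}$ points, which gives the lower bound.

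(2) If $v\neq0$, then some $\varphi_j(v_j)$ has infinite order, and its multiples do not stay in a small neighborhood of $0$.

(3) Two points have the same image under $\pi$ if and only if they are proximal. So an automorphism $\sigma$ induces a continuous map of $G$ commuting with a dense group of translations, that is, a translation by some $g\in G$. The fibers of $\pi$ with $2^s$ points are those over $\prod_j\varphi_j(\Z^{I_j})$. Hence $g$ belongs to this group, which is torsion-free. If $\sigma$ has finite order, then $g=0$. So $\sigma$ fixes the one-point fibers, and these are dense.
\end{proof}

\subsection{Modules have positive rank}
In this subsection $X$ satisfies~\eqref{H1}.

\begin{definition}
Let $\Gamma\leq\Z^d$ and let $E\subseteq\Z^d$ be nonempty and $\Gamma$-invariant. An \emph{$(E,\Gamma)$-module} is a vector space $\G$ over $\F$ that is a unital module over both $V(E)$ and $R_\Gamma$, with $t^\gamma(gf)=(t^\gamma g)(t^\gamma f)$ for $\gamma\in\Gamma$, $g\in V(E)$ and $f\in\G$. An element is \emph{free} if its annihilator in $R_\Gamma$ is zero. The \emph{rank} of $\G$ is its rank over $R_\Gamma$.
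\end{definition}

If $\G$ is a $V(S)$-module, a nonzero linear map $\delta\colon\G\to\F$ is an \emph{eigenfunctional for $V(S)$ at $x\in X$} if $\delta(gf)=g(x)\delta(f)$ for all $g\in V(S)$ and $f\in\G$. Note that every unital homomorphism $V(S)\to\F$ is evaluation at some point of $X$.

\begin{lemma}\label{lem:eigen}
If $f$ is a nonzero element of a $V(S)$-module $\G$, then there is an eigenfunctional $\delta$ for $V(S)$ with $\delta(f)=1$.
\end{lemma}
\begin{proof}
The annihilator of $f$ in $V(S)$ is a proper ideal, so by compactness all its elements vanish at some $x\in X$. Let $\mathfrak m$ be the ideal of functions in $V(S)$ vanishing at $x$. If $f=\sum g_if_i$ with $g_i\in\mathfrak m$, then $\prod(1+g_i)$ annihilates $f$ and equals $1$ at $x$, which is impossible. So there is a functional that vanishes on $\mathfrak m\G$ and not at $f$.
\end{proof}

For an $(E,\Gamma)$-module, we call the eigenfunctionals for $V(E)$ \emph{point functionals}, and we set
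$$
D(\delta,f)=\{\gamma\in\Gamma\colon\delta(t^\gamma f)=1\}.
$$
If $\delta$ is a point functional at $x$, then its translate $\delta\circ t^\gamma$ is one at $T^\gamma x$. The space of all functionals is compact under pointwise convergence, and a nonzero limit of point functionals is a point functional at a limit of the base points.

The next lemma is the usual way of producing half-spaces; compare~\cite{BoL}.

\begin{lemma}\label{lem:holes}
Let $k\geq1$, and for each $n$ let $D_n\subseteq\Z^k$ be a nonempty set that misses a Euclidean ball of radius $n$. Then there are $\gamma_n\in D_n$ and a nonzero homomorphism $\ell\colon\Z^k\to\R$ such that a subsequence of the sets $D_n-\gamma_n$ converges to a set $D$ with $0\in D\subseteq\{\ell\geq0\}$.
\end{lemma}
\begin{proof}
Let $\gamma_n$ be a point of $D_n$ nearest to the center $c_n$ of the ball. Pass to a subsequence along which $D_n-\gamma_n$ and $(\gamma_n-c_n)/|\gamma_n-c_n|$ converge, and let $\ell$ be the inner product with the limiting vector. If $\ell(\gamma)<0$, then $\gamma_n+\gamma$ is closer to $c_n$ than $\gamma_n$ is, for all large $n$.
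\end{proof}

\begin{proposition}\label{prop:rank}
Every nonzero $(E,\Gamma)$-module $\G$ contains a free element.
\end{proposition}
\begin{proof}
We induct on the rank of $\Gamma$, the case $\Gamma=0$ being trivial. Fix $p\in E$ and a nonzero $f\in\G$. Given a nonzero homomorphism $\ell\colon\Gamma\to\R$, let $\G_{\leq}$ be the span of the elements $g\,t^\gamma f$ with $\ell(\gamma)\leq0$ and $g\in V(p+\{\ell\leq0\})$. Define $\G_<$ in the same way, with both inequalities strict.

Suppose that $\G_\leq\neq\G_<$ for some $\ell$. Let $\Gamma'=\ker\ell$ and choose $\gamma_0$ with $\ell(\gamma_0)<0$. Then $\G_\leq/\G_<$ is a nonzero $(p+\gamma_0+\Gamma',\Gamma')$-module, so by induction some $h\in\G_\leq$ has a free class. Let $q\in R_\Gamma$ be nonzero. After multiplying by a monomial we may assume $\deg_\ell q=0$. Let $q_0$ be the part of $q$ with exponents in $\Gamma'$. Since $t^\gamma\G_\leq\subseteq\G_<$ when $\ell(\gamma)<0$, we have $qh\equiv q_0h\not\equiv0$ modulo $\G_<$. So $h$ is free.

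It remains to find such an $\ell$. Let $\delta$ be a point functional at some $x$, with $\delta(f)=1$.

\subsubsection*{Assume $D(\delta,f)$ is not syndetic in $\Gamma$}
By Lemma~\ref{lem:holes}, there are $\ell$ and a limit $\delta'$ of translates of $\delta$ with $0\in D(\delta',f)\subseteq\{\ell\geq0\}$. Then $\delta'$ vanishes on $\G_<$ but not at $f$.

\subsubsection*{Assume $D(\delta,f)$ is syndetic in $\Gamma$}
By~\eqref{H1}, the configuration $\gamma\mapsto\bigl(x(p+\gamma),\delta(t^\gamma f)\bigr)$ has an infinite $\Gamma$-orbit. So distinct translates of it agree on arbitrarily large balls. Apply Lemma~\ref{lem:holes} to their difference sets. We obtain $\ell$ and limits $(x_1,\delta_1)$, $(x_2,\delta_2)$ of translates of $(x,\delta)$ whose configurations agree on $\{\ell<0\}$ and differ at $0$. The functional $\delta_1+\delta_2$ vanishes on $\G_<$.

If $\delta_1(f)\neq\delta_2(f)$, it does not vanish at $f$. Otherwise $x_1(p)\neq x_2(p)$, and we choose $g\in V(\{p\})$ with $g(x_1)\neq g(x_2)$. The set $D(\delta_1,f)$ is syndetic, so it contains some $\gamma$ with $\ell(\gamma)<0$. Then $(\delta_1+\delta_2)(g\,t^\gamma f)=1$, and $g\,t^\gamma f\in\G_\leq$.
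\end{proof}

\begin{corollary}\label{cor:simple}
A nonzero $(E,\Gamma)$-module of rank at most one has rank exactly one, and it has no nonzero proper $(E,\Gamma)$-submodule.
\end{corollary}
\begin{proof}
Rank is additive in short exact sequences, and Proposition~\ref{prop:rank} applies to the submodule and to the quotient.
\end{proof}

We also need a version of Proposition~\ref{prop:rank} that controls leading terms. For $f\in\G$ and a given $\ell$, put
$$
\Fc_{<a}(f)=\sum_{\ell(\gamma)<a}V(E)\,t^\gamma f .
$$

\begin{lemma}\label{lem:leading}
Let $\delta$ be a point functional on an $(E,\Gamma)$-module $\G$, and suppose that $0\in D(\delta,f)\subseteq\{\ell\geq0\}$. Let $E'\subseteq E$ be nonempty and invariant under $\Gamma'=\ker\ell$. Then there is $h\in R_{\Gamma'}V(E')f$ such that $qh\notin\Fc_{<\deg_\ell q}(f)$ for every nonzero $q\in R_\Gamma$. In particular, $h$ is free.
\end{lemma}
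\begin{proof}
The functional $\delta$ vanishes on $\Fc_{<0}(f)$ but not at $f$. So the image of $R_{\Gamma'}V(E')f$ in $\G/\Fc_{<0}(f)$ is a nonzero $(E',\Gamma')$-module. Choose $h$ whose class in this module is free. If $\deg_\ell q=0$, then $qh\equiv q_0h\not\equiv0$ modulo $\Fc_{<0}(f)$, as in the preceding proof. The general case follows by translation.
\end{proof}

\subsection{Consequences of the complexity bound}
Under~\eqref{H2}, the module $M$ has rank at most one. Indeed, the translates of two $R$-independent elements would give $P_X(N)\geq2N^d-O(N^{d-1})$.

\begin{corollary}\label{cor:rigid}
Suppose that $X$ satisfies~\eqref{H2}.
\begin{enumerate}
\item If $X$ satisfies~\eqref{H1}, then $M$ has rank one and $X$ is minimal.
\item Every factor map from $X$ onto a subshift $X'$ satisfying~\eqref{H1} is a conjugacy.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), the functions vanishing on a closed invariant set form a submodule of $M$, and Corollary~\ref{cor:simple} applies. For (2), regard $M$ as a $(\Z^d,\Z^d)$-module for the subshift $X'$. The functions lifted from $X'$ form a nonzero submodule, which must be all of $M$.
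\end{proof}

By a \emph{coordinate half-space} of $\Z^k$ we mean a set $\{p_i<m\}$ or $\{p_i>m\}$. Up to translation there are $2k$ of these, and we refer to the translation classes as \emph{directions}.

\begin{proposition}\label{prop:homoclinic}
Assume~\eqref{H1} and~\eqref{H2}. There is a nonzero linear functional $\mu$ on $M$ such that, in each of the $2d$ directions, $\mu$ vanishes on $V(H)$ for some coordinate half-space $H$.
\end{proposition}
\begin{proof}
Write $Q_N^s=[s,N-s)^d$. Fix a free element $f_0\in V([-r,r]^d)$. Since $M$ has rank one, there is an $R$-linear map $\Phi_0$ from $M$ to the fraction field of $R$ with $\Phi_0(f_0)=1$. The translates $t^uf_0$ with $u\in Q_N^r$ lie in $V(Q_N)$ and span a space of dimension $(N-2r)^d$. For $N\in\Nc$, this space has codimension at most $C'N^{d-1}$ in $V(Q_N)$, where $C'=C+2dr$.

\subsubsection*{Step 1: Clearing denominators}
Let $f\in V([-s,s]^d)$ and write $\Phi_0(f)=p/q$ in lowest terms. Let $w_1,\dots,w_d$ be the diameters of the coordinate projections of the set of exponents of $q$, and let $w(q)=\sum w_i$. The images under $\Phi_0$ of the $t^uf$ with $u\in Q_N^s$ span, modulo $R$, a space of dimension
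$$
(N-2s)^d-\prod_i(N-2s-w_i)=w(q)N^{d-1}+O(N^{d-2}).
$$
Letting $N\to\infty$ in $\Nc$ gives $w(q)\leq C'$.

The set of denominators is closed under least common multiples. Indeed, suppose that $\Phi_0(f)$ and $\Phi_0(f')$ have denominators $q$ and $q'$, and let $\lambda$ be the product of the primes of $R$ that divide $q$ and $q'$ to the same positive order. Then $\Phi_0(f+\lambda f')$ has denominator $\operatorname{lcm}(q,q')$. Since $w$ is additive and vanishes only on units, a denominator $q_0$ of maximal width is divisible by all the others. So $\Phi=q_0\Phi_0$ maps $M$ into $R$.

\subsubsection*{Step 2: Bounding degrees}
Let $\deg$ denote the degree in the first coordinate, and put $h_0=\deg\Phi(f_0)$. Suppose that $f\in V([-s,0]\times[-s,s]^{d-1})$ and that $\Phi(f)$ is nonzero of degree $h>h_0-r$. Consider the translates $t^uf$ with
$$
N-1-r+h_0-h<u_1\leq N-1\quad\text{and}\quad s\leq u_i<N-s\ \text{ for }i>1 .
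$$
For large $N$ they lie in $V(Q_N)$. Their images under $\Phi$ have distinct lexicographic leading monomials, of degree greater than that of any $\Phi(t^uf_0)$ with $u\in Q_N^r$. Therefore
$$
(h-h_0+r)(N-2s)^{d-1}\leq C'N^{d-1},
$$
and so $h\leq h_0-r+C'$. This bound does not depend on $s$.

Let $\mu(f)$ be the constant term of $\Phi(f)$. Then $\mu\neq0$, and $\mu$ vanishes on $V(\{p_1<m\})$ when $m$ is sufficiently negative. The other directions are symmetric.
\end{proof}

\section{Asymptotic pairs}\label{sec:pairs}

Two distinct points form an \emph{asymptotic pair} if they differ at only finitely many sites.

\begin{proposition}\label{prop:pair}
Assume~\eqref{H1} and~\eqref{H2}. If $X$ contains an asymptotic pair $x,y$, then $X$ is conjugate to a Sturmian $\Z^d$-system.
\end{proposition}
\begin{proof}
By Corollary~\ref{cor:rigid}, $X$ is minimal. Fix an invariant probability measure $m$. It has full support and no atoms. Write $x_u=T^ux$ and $y_u=T^uy$. By~\eqref{eq:sep}, these points are all distinct. We say that $f\in M$ \emph{jumps at $u$} if $f(x_u)\neq f(y_u)$. Each $f$ has finitely many jumps, and
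$$
\Delta(f)=\sum_u\bigl(f(x_u)+f(y_u)\bigr)t^{-u}
$$
defines a nonzero $R$-linear map $M\to R$. Its kernel $\Bc$ is an invariant subalgebra. Since $M$ has rank one, $\Bc$ contains no free element.

\subsubsection*{Step 1: $\Delta$ is not onto}
Suppose that $\Delta(\chi)=1$. Then $\chi$ jumps only at $0$, and $M=R\chi+\Bc$. Let $\pi\colon X\to Z$ be the factor map that identifies two points when all functions in $\Bc$ agree on them.

Assume first that $Z$ is infinite. If $b\in\Bc$ and $b(x)=0$, then $b\chi\in\Bc$. So $\chi$ is constant on every fiber of $\pi$ other than that of $x$. The minimal system $Z$ is uncountable, so there is $z\in X$ with $\pi(z)$ outside the orbit of $\pi(x)$. Every translate of $\chi$ is constant on the fiber of $z$, and so this fiber is $\{z\}$. By compactness there is a nonempty clopen set $K$, with indicator in $\Bc$, on which the letter at the origin is constant.

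Finitely many translates of $K$ cover $X$. Code $X$ by the partition they generate. If a coded point is constant on a set $u+\Z v$, then the original point is constant on a translate of that set. So the coded subshift satisfies~\eqref{H1}. Its local functions lie in $\Bc$, and by Proposition~\ref{prop:rank} one of them is free, a contradiction.

Assume now that $Z$ is finite, and let $K$ be the fiber of $x$. It is clopen and contains $y$. Its stabilizer $\Lambda$ has finite index and contains every $u$ with $T^uK\cap K\neq\emptyset$. For $u\neq0$, the function
$$
\bigl(\chi+\chi(x_{-u})\bigr)\bigl(t^u\chi+\chi(x_u)\bigr)
$$
has no jumps and vanishes at $x$, so it vanishes on $K$. Thus the pair $(\chi,t^u\chi)$ omits one of its four possible values on $K$.

For nonzero $u\in\Lambda$, the function $t^u\chi$ agrees at $x$ and $y$, while $\chi$ does not. So one of the values $(0,1)$ and $(1,0)$ is taken on $K$. The two corresponding clopen subsets of $K$ have equal measure, and so both values are taken. In particular, there are $z\in K$ and $\lambda\in\Lambda$ with $\chi(z)\neq\chi(T^\lambda z)$. Choose $u\neq0$ with $T^uz$ very close to $z$. Then $u\in\Lambda$, and $(\chi,t^u\chi)$ takes the values $(0,0)$ and $(1,1)$ at the points $z$ and $T^\lambda z$, in some order. So all four values occur, a contradiction.

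\subsubsection*{Step 2: Cycles are periodic}
Call $W\subseteq\Z^d$ a \emph{cycle} if every $f\in M$ has an even number of jumps in $W$. The cycles form a closed, translation invariant group $\Cc$ under symmetric difference. By Step 1, $\Cc$ contains a nonempty set.

Suppose that $\Cc$ is infinite. Then nonempty cycles miss arbitrarily large balls, and Lemma~\ref{lem:holes} gives a cycle $W$ with $0\in W\subseteq\{\ell\geq0\}$. There is a half-space $H=\{\ell>a\}$ on which $x_u$ and $y_u$ agree for all $u\in W$. Let $f$ jump at $0$. By~\eqref{eq:sep}, there is $g\in V(H)$ with $g(x)=1$ and with $g(x_u)=0$ at every other jump $u$ of $f$. Then $gf$ has exactly one jump in $W$, a contradiction.

So $\Cc$ is finite. Fix a nonempty cycle $W$ that is minimal under inclusion. Its stabilizer $\Lambda$ has finite index in $\Z^d$. Let $Y$ be the closure of $\{x_u,y_u\colon u\in W\}$. The minimal system $X$ is a finite disjoint union of clopen $\Lambda$-minimal sets, and $Y$ is closed and $\Lambda$-invariant, so $Y$ is clopen. Rescale $m$ so that $m(Y)=1$.

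\subsubsection*{Step 3: A circular order}
Form a graph whose vertices are the patterns on $[-n,n]^d$. For each $u\in W$ such that $x_u$ and $y_u$ have different patterns, join these patterns by an edge labeled $u$. Every vertex has even degree because $W$ is a cycle. So a fixed $u_0\in W$ lies on a simple circuit $W_n$ for all large $n$. Any limit of the sets $W_n$ is a cycle contained in $W$ and containing $u_0$, and hence it equals $W$.

Orient the circuits, and pass to a subsequence along which the orientation of each edge and the circular order of each finite set of edges stabilize. This gives a circular order on $W$ and, for each $u\in W$, a \emph{tail} $a_u$ and a \emph{head} $b_u$ with $\{a_u,b_u\}=\{x_u,y_u\}$. For distinct $u,u'\in W$, let the \emph{arc} $A(u,u')$ be the closure of
$$
\{b_u,a_{u'}\}\cup\{x_v,y_v\colon v\text{ lies strictly between $u$ and $u'$}\}.
$$
Following the circuits $W_n$ for large $n$, we see that
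\begin{equation}\label{eq:arc}
\text{if $f\in M$ has no jump strictly between $u$ and $u'$, then $f$ is constant on $A(u,u')$.}
\end{equation}

The only cycles contained in $W$ are $\emptyset$ and $W$. By linear duality, every finite subset of $W$ of even size is the set of jumps in $W$ of some $f\in M$. Applying~\eqref{eq:arc} to a function whose jumps in $W$ are $u$ and $u'$ shows that $A(u,u')$ and $A(u',u)$ are disjoint. So for each finite $W'\subset W$ with at least two elements, the arcs between consecutive elements of $W'$ partition $Y$ into nonempty clopen sets. By~\eqref{eq:arc}, their diameters tend to zero as $W'$ exhausts $W$, and hence so do their measures.

Starting from $u_0$, assign to these arcs consecutive closed intervals of $\T$, with lengths equal to their measures. The assignments are compatible with refinement, and in the limit they define a continuous surjection $\theta\colon Y\to\T$ that sends $m$ to Lebesgue measure. We have $\theta(x_u)=\theta(y_u)$ for $u\in W$. No other points are identified: two distinct points with the same image eventually lie in the two arcs adjacent to one fixed $u\in W$, and these arcs shrink to $a_u$ and $b_u$. Thus $Y$ is the circle with the points $\theta(x_u)$, $u\in W$, split in two.

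\subsubsection*{Step 4: Identifying the action}
Each element of $\Lambda$ induces a homeomorphism of $\T$ preserving Lebesgue measure, that is, an isometry. A nonzero element cannot induce an isometry of finite order, as $X$ has no periodic points. So $\Lambda$ acts by rotations, through an injective homomorphism $\rho\colon\Lambda\to\T$. It follows that $Y$ is $\Lambda$-minimal, and so any two translates of $Y$ are equal or disjoint.

Suppose that $x_u\in Y$. Since $x_u$ and $y_u$ are asymptotic, we have $y_u\in Y$ and $\theta(x_u)=\theta(y_u)$, and so $u\in W$. Thus $W=\{u\colon x_u\in Y\}$. Consequently $\Lambda$ is the stabilizer of $Y$, and $W=u_0+\Lambda$. Put
$$
G=(\Z^d\times\T)/\{(\lambda,-\rho(\lambda))\colon\lambda\in\Lambda\},
$$
and let $\varphi(u)$ be the class of $(u,0)$. The circle $\T$ has finite index in $G$ and is divisible, so $G\cong\T\times L$ with $L$ finite. The homomorphism $\varphi$ is injective and has dense image. Sending $T^uz$, for $z\in Y$, to the class of $(u,\theta(z))$ defines a factor map $X\to G$. It identifies exactly the pairs $x_u,y_u$, and these lie over the points $\varphi(u-u_0)$. Hence $X$ is conjugate to $\widehat G$.
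\end{proof}

\section{Boundary layers}\label{sec:layers}

Throughout this section $X$ satisfies~\eqref{H1} and~\eqref{H2}. We identify $\Z^k$ with $\Z^k\times\{0\}\leq\Z^d$.

\subsection{The layer modules}
For $0\leq k\leq d$ we define a quotient $\G_k$ of $V(\Z^k\times(-\infty,0]^{d-k})$. For $S\subseteq\Z^k$, we write $\G_k(S)$ for the image in $\G_k$ of $V(S\times(-\infty,0]^{d-k})$, and $\G_k(S;r)$ for the image of $V(S\times[-r,0]^{d-k})$. The definition is recursive:
$$
\G_d=M,\qquad\G_{k-1}=\G_k(\{p_k\leq0\})\big/\G_k(\{p_k<0\}).
$$
Put
$$
\Af_k(S)=V\bigl(S\times(-\infty,-1]^{d-k}\bigr),\qquad\Af_k=\Af_k(\Z^k).
$$
By descending induction, $\G_k$ is a $(\Z^k\times(-\infty,-1]^{d-k},\Z^k)$-module, and $\G_k(S)$ is stable under multiplication by $\Af_k(S)$.

A nonzero functional on $\G_k$ is \emph{homoclinic} if, in each of the $2k$ directions, it vanishes on $\G_k(H)$ for some coordinate half-space $H\subset\Z^k$. If $\mu$ is homoclinic, then
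\begin{equation}\label{eq:Phi}
\Phi_\mu(f)=\sum_{u\in\Z^k}\mu(t^{-u}f)\,t^u
\end{equation}
is a finite sum, and $\Phi_\mu\colon\G_k\to R_{\Z^k}$ is a nonzero $R_{\Z^k}$-linear map.

\begin{lemma}\label{lem:layers}
Each $\G_k$ has rank one and carries a homoclinic functional. For $k\geq1$ there is a constant $C_k$ such that, for every $r$,
\begin{equation}\label{eq:growth}
\dim\G_k\bigl([0,N)^k;r\bigr)\leq N^k+C_kN^{k-1}\quad\text{for all sufficiently large }N\in\Nc .
\end{equation}
\end{lemma}
It is important later that $C_k$ does not depend on $r$.
\begin{proof}
For $k=d$, this is Corollary~\ref{cor:rigid}, Proposition~\ref{prop:homoclinic} and~\eqref{H2}. We pass from $k$ to $k-1$.

Translate a homoclinic functional on $\G_k$ so that it vanishes on $\G_k(\{p_k<0\})$ but not on $\G_k(\{p_k\leq0\})$. It induces a homoclinic functional on $\G_{k-1}$. In particular $\G_{k-1}\neq0$. Any two elements of $\G_k(\{p_k\leq0\})$ satisfy a nontrivial linear relation over $R_{\Z^k}$. Its terms of top degree in the $k$th coordinate give a nontrivial relation between their classes in $\G_{k-1}$. So $\G_{k-1}$ has rank one, by Corollary~\ref{cor:simple}.

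Now let $k\geq2$, put $J=[0,N)^{k-1}$, and let $e(m)=\dim\G_{k-1}(J;m)$. Filtering by the subspaces $\G_k(J\times[0,m];r)$ gives
$$
\dim\G_k\bigl([0,N)^k;r\bigr)\geq\sum_{m=0}^{N-1}e(\min(m,r)).
$$
Since $\G_{k-1}$ has a free element, there is $r_0$ such that $e(m)\geq(N-r_0)^{k-1}$ whenever $m,N\geq r_0$. For $r\geq r_0$ and large $N\in\Nc$, we obtain
$$
(N-r)\bigl(e(r)-(N-r_0)^{k-1}\bigr)\leq N^k+C_kN^{k-1}-(N-r_0)^k\leq(C_k+kr_0)N^{k-1}.
$$
Taking $N\geq2r$ gives~\eqref{eq:growth} with $C_{k-1}=2(C_k+kr_0)$.
\end{proof}

By Corollary~\ref{cor:simple}, each $\G_k$ is simple. We call $\G_k$ \emph{discrete} if it contains an \emph{eigenvector}, meaning a nonzero $e$ for which there is $z\in X$ with $ge=g(z)e$ for all $g\in\Af_k$. In this case the translates of $e$ span a submodule, hence all of $\G_k$. They form a basis because $\G_k$ has rank one.

The one-dimensional space $\G_0$ is discrete. The module $\G_d$ is not, since the constant function $1$ is not free.

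The construction can be carried out after any permutation of the coordinates and any change of their signs. These operations affect neither the hypotheses nor the conclusion of Theorem~\ref{th:main}. \emph{From now on, $k$ is the least integer such that $\G_k$ fails to be discrete for some such choice of coordinates, and we fix that choice.} Thus $1\leq k\leq d$. We abbreviate $\G=\G_k$ and $\Af=\Af_k$.

Permuting the first $k$ coordinates or changing their signs does not alter $\G$. So by the minimality of $k$, the layer module of $\G$ is discrete in each of the $2k$ directions.

\subsection{A localized functional}

\begin{proposition}\label{prop:flip}
Suppose that $k\geq2$. There are a homoclinic functional $\nu$ on $\G$, a point $x\in X$ and a finite box $B\subset\Z^k$ such that $\nu$ is an eigenfunctional for $\Af(\Z^k\setminus B)$ at $x$.
\end{proposition}
\begin{proof}
We say that a functional is \emph{adapted} to a direction if, for some half-space $H$ in that direction, it vanishes on $\G(H)$ and is an eigenfunctional for $\Af(H)$.

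\subsubsection*{Step 1: Uniqueness}
We treat the direction of $H_m=\{p_k<m\}$; the others are symmetric. Let $e\in\G(H_1)$ represent an eigenvector of $\G_{k-1}$, with associated point $z$. The elements $t^ue$ with $u_k=m$ form a basis of $\G(H_{m+1})/\G(H_m)$, and
\begin{equation}\label{eq:triangular}
g\,t^ue\in g(T^{-u}z)\,t^ue+\G(H_{u_k})\qquad\text{for }g\in\Af(H_{u_k}).
\end{equation}

Let $H=H_m$, and let $S\subseteq H$ contain arbitrarily large cubes of $\Z^k$. Suppose that $\lambda$ vanishes on $\G(H)$ and is an eigenfunctional for $\Af(S)$ at some point $x'$. Choose $u$ with $\lambda(t^ue)=1$ and with $u_k$ minimal. Then $u_k\geq m$, and $\lambda$ vanishes on $\G(H_{u_k})$. By~\eqref{eq:triangular},
$$
g(x')=g(T^{-u}z)\qquad\text{for all }g\in\Af(S).
$$
By~\eqref{eq:sep}, this determines $u$ from $x'$.

It follows that, for given $x'$, there is at most one such $\lambda$. For the sum of two distinct ones would be a third, and yet it would vanish at $t^ue$. Now let $g\in\Af(H)$. The functional $f\mapsto\lambda(gf)$ is either zero or has the same properties as $\lambda$, so it equals $0$ or $\lambda$. We conclude that
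\begin{equation}\label{eq:upgrade}
\lambda\text{ is an eigenfunctional for all of }\Af(H).
\end{equation}
Finally, any two functionals adapted to this direction can be translated so that $u=0$ for both. They then vanish on a common $\G(H)$ and are eigenfunctionals for $\Af(H)$ at $z$, so they are equal. Thus a functional adapted to a given direction is unique up to translation.

\subsubsection*{Step 2: Compatibility}
Consider two directions that involve different coordinates. By Lemma~\ref{lem:layers}, there are half-spaces $H$ and $H'$ in these directions such that $\G/(\G(H)+\G(H'))$ is nonzero. This quotient is a module over $\Af(H\cap H')$, so it has an eigenfunctional by Lemma~\ref{lem:eigen}. Applying~\eqref{eq:upgrade} to $H$ and to $H'$, with $S=H\cap H'$, shows that this functional is adapted to both directions.

Since $k\geq2$, any two directions are joined by a chain of such pairs. By Step 1, a single functional $\nu$ is adapted to all $2k$ directions. It is therefore homoclinic. It is also an eigenfunctional for the algebra generated by the corresponding $2k$ algebras $\Af(H)$, and this contains $\Af(\Z^k\setminus B)$ for a large box $B$.
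\end{proof}

\begin{corollary}\label{cor:top}
If $k=d\geq2$, then $X$ contains an asymptotic pair.
\end{corollary}
\begin{proof}
Let $F$ be the finite set of points of $X$ that agree with $x$ outside $B$. If $f\in M$ vanishes on $F$, then by compactness $gf=0$ for some $g\in V(\Z^d\setminus B)$ with $g(x)=1$, and so $\nu(f)=0$. Hence $\nu$ is a nonempty sum of evaluations at points of $F$. It vanishes on the constant function $1$, so $|F|\geq2$.
\end{proof}

\subsection{The support is syndetic}
The next proposition rules out a layer that is supported on a thin set, such as a neighborhood of a slanted or irrational line.

\begin{proposition}\label{prop:syndetic}
There are a point functional $\delta$ on $\G$ and an element $f\in\G$ such that $D(\delta,f)$ is syndetic in $\Z^k$.
\end{proposition}
\begin{proof}
We suppose not, and show that $\G$ is discrete. Fix a nonzero $f_*\in\G$. By Lemmas~\ref{lem:eigen} and~\ref{lem:holes}, there are a nonzero homomorphism $\ell\colon\Z^k\to\R$ and a point functional $\delta$, at some $z\in X$, with
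\begin{equation}\label{eq:half}
0\in D(\delta,f_*)\subseteq\{\ell\geq0\}.
\end{equation}
Since $\G$ is simple, it is the union of the spaces $\Fc_{<b}(f_*)$. So $\ell$ is bounded below on each $D(\delta,f)$. The elements $f$ with $D(\delta,f)=\emptyset$ form a proper submodule, and so
\begin{equation}\label{eq:inj}
f\mapsto D(\delta,f)\text{ is injective.}
\end{equation}
Let $\Phi$ be the map~\eqref{eq:Phi} associated with any homoclinic functional if $k=1$, and with the functional $\nu$ of Proposition~\ref{prop:flip} if $k\geq2$. Since $\G$ has rank one, $\Phi(f)\neq0$ if and only if $f$ is free.

\subsubsection*{Step 1: A degree bound}
We claim that for each $f\in\G$ there is $a=a(f)$ such that
\begin{equation}\label{eq:deg}
\text{every exponent $u$ of $\Phi(gf)$, $g\in\Af$, satisfies $\ell(u)\leq a$.}
\end{equation}
Apply Lemma~\ref{lem:leading} to $f_*$, with $E'=E$, to obtain $h$. Suppose that $f'\in\Fc_{<b}(f_*)$ and $\Phi(f')\neq0$. Then $q'f'=qh$ for some nonzero Laurent polynomials $q,q'$. Since $q'f'\in\Fc_{<b+\deg_\ell q'}(f_*)$, we have $\deg_\ell q<b+\deg_\ell q'$. From $q'\Phi(f')=q\Phi(h)$ we get
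$$
\deg_\ell\Phi(f')<b+\deg_\ell\Phi(h).
$$
As $\Fc_{<b}(f_*)$ is stable under $\Af$, the claim follows.

\subsubsection*{Step 2: The case $k=1$}
The set $D(\delta,f_*)$ misses arbitrarily long intervals on both half-lines, since otherwise a limit of its translates would be syndetic. So~\eqref{eq:half} also holds for $-\ell$, with another point functional, and Step 1 applies to both $\ell$ and $-\ell$. Thus $\Phi(\Af f_*)$ is finite-dimensional.

A nonzero sequence that vanishes on a half-line satisfies no nontrivial linear recurrence. So by~\eqref{eq:inj}, every nonzero element of $\G$ is free, and $\Phi$ is injective. Therefore $\Af f_*$ is finite-dimensional. A minimal nonzero $\Af$-submodule of it is spanned by an eigenvector, because every element of $\Af$ is idempotent. So $\G$ is discrete.

\subsubsection*{Step 3: The case $k\geq2$}
Let $x$ and $B$ be as in Proposition~\ref{prop:flip}. For $f\in\G$, put
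$$
S_f=\{p\in\Z^k\colon\ell(p)>a(f)+\max\nolimits_B\ell\}.
$$
We claim that
\begin{equation}\label{eq:diag}
\Phi(gf)=\sum_ug(T^{-u}x)\,\nu(t^{-u}f)\,t^u\qquad\text{for all }g\in\Af(S_f).
\end{equation}
If $\ell(u)>a(f)$, the coefficient of $t^u$ vanishes on both sides by~\eqref{eq:deg}. If $\ell(u)\leq a(f)$, then $S_f-u$ is disjoint from $B$, and the coefficients agree by Proposition~\ref{prop:flip}.

Next we show that $\Phi$ is injective. Suppose that $f\neq0$ and $\Phi(f)=0$. The set $D(\delta,f)$ is nonempty and $\ell$ is bounded below on it. Translate $\delta$ by elements of $D(\delta,f)$ on which $\ell$ approaches its infimum, and pass to a limit. This gives a point functional $\delta'$ with $0\in D(\delta',f)\subseteq\{\ell\geq0\}$. Lemma~\ref{lem:leading}, with $E'=S_f\times(-\infty,-1]^{d-k}$, now gives a free element of $R_{\ker\ell}\,\Af(S_f)f$. But $\Phi$ vanishes on this space by~\eqref{eq:diag}, a contradiction.

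Let $S=S_{f_*}$. By~\eqref{eq:diag} and injectivity, $\Af(S)f_*$ is finite-dimensional. As in Step 2, it contains a nonzero $e$ such that, for some $z'\in X$, we have $ge=g(z')e$ for all $g\in\Af(S)$. If $\gamma\in D(\delta,e)$, then
$$
g(T^\gamma z)=\delta\bigl(t^\gamma(ge)\bigr)=g(z')\qquad\text{for all }g\in\Af(S).
$$
By~\eqref{eq:sep} and~\eqref{eq:inj}, $D(\delta,e)$ therefore consists of a single point $\gamma$. For any $g\in\Af$, the elements $ge$ and $g(T^\gamma z)e$ have the same image under the map~\eqref{eq:inj}, so they are equal. Thus $e$ is an eigenvector and $\G$ is discrete.
\end{proof}

\section{Completing the proof of the main theorem}\label{sec:end}

By Proposition~\ref{prop:sturm}, a Sturmian product satisfies the complexity bound and does not have periodic tubes. In view of the recoding in Section~\ref{sec:conv}, Theorem~\ref{th:main} reduces to the following statement.

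\begin{theorem*}
A subshift $X\subseteq\A^{\Z^d}$ satisfying~\eqref{H1} and~\eqref{H2} is conjugate to a Sturmian product.
\end{theorem*}

\begin{proof}
We induct on $d$. By Corollary~\ref{cor:rigid}, $X$ is minimal.

Let $d=1$. The function $P_X$ is strictly increasing~\cite{MH1}, so $P_X(n)-n$ is eventually constant. We use the classification of such sequences~\cite{Co,Pa,Ca1}: a one-sided sequence with $n+c$ words of length $n$, for all large $n$, is a finite word followed by the image of a Sturmian sequence under a morphism $\tau$ with $\tau(01)\neq\tau(10)$. Every classical Sturmian subshift contains two points that differ only by replacing one occurrence of $01$ with $10$. Their images under $\tau$ form an asymptotic pair in $X$, and Proposition~\ref{prop:pair} applies.

Let $d\geq2$, and let $k$ be as in Section~\ref{sec:layers}. If $k=d$, we are done by Corollary~\ref{cor:top} and Proposition~\ref{prop:pair}. So assume that $k<d$, and write points of $\Z^d$ as $(u,p)\in\Z^k\times\Z^{d-k}$.

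\subsubsection*{Step 1: A Sturmian product in dimension $k$}
Let $\delta$ and $f$ be as in Proposition~\ref{prop:syndetic}, with $\delta$ a point functional at $x$ and $f\in\G([-s,s]^k;s)$. Say that $D(\delta,f)$ meets every cube of side $n_0$. Let $Y$ be a $\Z^k$-minimal subset of the closure of the $\Z^k$-orbit of $x$. Taking limits, at every $y\in Y$ there is a point functional $\delta_y$ such that $D(\delta_y,f)$ meets every cube of side $n_0$.

For $r\geq1$ and $y\in Y$, let $c_r(y)$ be the restriction of $y$ to $\{0\}\times[-r,-1]^{d-k}$. Let $Y_r$ be the minimal $\Z^k$-subshift obtained by coding $Y$ with $c_r$. It satisfies~\eqref{H1}.

Let $N\geq n_0+2s$, and choose $y_1,\dots,y_P\in Y$ representing the distinct patterns of $Y_r$ on $[0,N)^k$. Choose $g_i\in V([0,N)^k\times[-r,-1]^{d-k})$ with $g_i(y_j)=1$ exactly when $i=j$. Choose $\gamma_i\in D(\delta_{y_i},f)$ with $\gamma_i+[-s,s]^k\subseteq[0,N)^k$. The elements $g_it^{\gamma_i}f$ lie in $\G([0,N)^k;\max(r,s))$ and are dual to the functionals $\delta_{y_j}$, so they are linearly independent. By~\eqref{eq:growth},
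\begin{equation}\label{eq:Yr}
P_{Y_r}(N)\leq N^k+C_kN^{k-1}\quad\text{for all sufficiently large }N\in\Nc .
\end{equation}
By the induction hypothesis, $Y_1$ is conjugate to a Sturmian product. By Corollary~\ref{cor:rigid}, each of the natural maps $Y_r\to Y_1$ is a conjugacy.

\subsubsection*{Step 2: There are finitely many slices}
We may now regard all the $c_r$ as codings of a single Sturmian product. Their jump sets $J_j(r)$ are nonempty and increase with $r$. Comparing Proposition~\ref{prop:sturm} with~\eqref{eq:Yr} gives
$$
\sum_jw(J_j(r))\leq C_k\qquad\text{for every }r.
$$
So the jump sets stabilize, and all the $c_r$ are constant on the atoms of one finite partition. Hence there is $r$ such that $c_r(y)$ determines the whole restriction of $y\in Y$ to $\{0\}\times(-\infty,-1]^{d-k}$.

Fix $y\in Y$, with coding $\zeta_0\in Y_r$. Let $\eta\in X$ be a limit point of the sequence $T^{(0,-n(1,\dots,1))}y$. Then $\eta(u,p)$ depends only on $\zeta_0(u)$ and $p$. So we can write $\eta(u,p)=\rho_0(p)(\zeta_0(u))$, where $\rho_0$ is a configuration on $\Z^{d-k}$ whose letters are functions from the alphabet of $Y_r$ to $\A$.

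Let $Z_2$ be a minimal subshift in the orbit closure of $\rho_0$. Let $Z_1$ be obtained from $Y_r$ by identifying two letters when every function occurring in $Z_2$ agrees on them. The formula
$$
\Psi(\zeta,\rho)(u,p)=\rho(p)(\zeta(u))
$$
defines an equivariant map $\Psi\colon Z_1\times Z_2\to X$, which is onto because $X$ is minimal. Both $Z_1$ and $Z_2$ inherit~\eqref{H1} from $X$. By Corollary~\ref{cor:rigid}, $Z_1$ is conjugate to $Y_r$, and thus to a Sturmian product.

\subsubsection*{Step 3: $\Psi$ is a conjugacy}
Suppose that $\Psi(\zeta,\rho)=\Psi(\zeta',\rho')$. By minimality, every letter of $Z_1$ occurs in both $\zeta$ and $\zeta'$, and every letter of $Z_2$ occurs in both $\rho$ and $\rho'$. Therefore $\zeta(u)=\zeta(u')$ if and only if the common image has equal slices over $u$ and $u'$, and the same is true of $\zeta'$. So $\zeta'=\sigma\circ\zeta$ for a permutation $\sigma$ of the alphabet of $Z_1$.

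Since $Z_1$ is minimal, $\sigma$ defines an automorphism of $Z_1$ of finite order. By Proposition~\ref{prop:sturm} it is the identity. Thus $\zeta'=\zeta$, and it follows that $\rho'=\rho$.

\subsubsection*{Step 4: The second factor}
As $\Psi^{-1}$ is a sliding block code, there is $b$ with $P_{Z_1}(n)P_{Z_2}(n)\leq P_X(n+b)$ for all $n$. Since $P_{Z_1}(n)\geq n^k$ for large $n$, we obtain
$$
P_{Z_2}(n)\leq n^{d-k}+O(n^{d-k-1})\qquad\text{for }n+b\in\Nc .
$$
So $Z_2$ satisfies~\eqref{H1} and~\eqref{H2}, and by the induction hypothesis it is conjugate to a Sturmian product. Hence so is $X\cong Z_1\times Z_2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
If $(P_X(n)-n^d)/n^{d-1}\to\infty$, the assertions about $X$ are clear. Otherwise Theorem~\ref{th:main} applies, and Proposition~\ref{prop:sturm} gives the lower bound together with $a=\sum_jw(J_j)\geq s$.

For equality, let $1,\alpha_1,\dots,\alpha_d$ be rationally independent with $0<\alpha_1<1$. Take $G=\T$ and $\varphi(u)=u\cdot\alpha$, and code $\widehat G$ by the indicator of the arc $[0,\alpha_1)$. The translates of this arc separate the points of $\widehat G$, and the jump set is $\{0,e_1\}$. So $P_X(n)=(n+1)n^{d-1}$ for large $n$.
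\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:minimal}]
Suppose that the lower limit is not $+\infty$. If a point has the same pattern on all the cubes $Q_r+jv$, then minimality of $T^v$ forces $P_X(r)=1$, which is impossible for infinite $X$. So $X$ does not have periodic tubes, and it is conjugate to a Sturmian product. If there were two or more factors, $T^{e_1}$ would act trivially on one of them. If $L$ were nontrivial, $T^{|L|e_1}$ would preserve each circle of $G$. Both contradict minimality. The converse follows from Proposition~\ref{prop:sturm}.
\end{proof}

\section{Further directions}

Theorem~\ref{th:main} does not classify the subshifts in its first alternative, and the direction $v$ of the tubes is allowed to depend on their thickness. We do not know whether, under the complexity bound, a single direction always suffices. The proof of Proposition~\ref{prop:rank} needs one window that excludes periodic lines in all directions at once, so a different argument would be required. The theorem is also asymptotic, and it says nothing about a bound on a single cube or rectangle, which is the setting of Nivat's Conjecture.

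Some of the argument survives with a larger error term. If $X$ does not have periodic tubes and $\liminf P_X(n)/n^d<2$, then $M$ still has rank one, and so $X$ is still minimal. The error term $O(n^{d-1})$ enters in Proposition~\ref{prop:homoclinic} and in~\eqref{eq:growth}. It would be interesting to know whether the weaker condition $P_X(n)/n^d\to1$ forces discrete spectrum.

Finally, the coordinate blocks in Theorem~\ref{th:main} reflect the ways in which a cube is a product of lower dimensional cubes. For dilates of another convex body, we expect the possible factors to correspond to the decompositions of that body as a direct product. In particular, a ball should allow only a single rotation.

\end{document}
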